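\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\n}{\nabla}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The least conformal Yang--Mills energy of nontrivial bundles over
spheres via eigenvalues of fundamental matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the conformally invariant energy $\int|F|^{n/2}$ of connections over
the sphere $S^n$. For $n\ge15$ we find its least value over all metric
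connections on all nontrivial vector bundles, of any rank. It is attained only
by the Levi-Civita connection of the round metric and its conformal images. This
extends the instanton bound on $S^4$ to high dimensions, and it applies to
bundles whose real characteristic classes all vanish. The main step is the
optimal estimate for the cubic term of the Bochner formula, which we get from the
largest eigenvalues of two fundamental matrices and a skew-symmetric version of
Lu's inequality. For $5\le n\le14$ we obtain an explicit bound, which we do not
claim to be optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a metric connection with curvature $F$ on a Riemannian vector bundle
$E$ of rank $N$ over the unit sphere $S^n$. We use the norms
$|\xi|^2=\frac12\tr(\xi^T\xi)$ on $\so(N)$ and $|F|^2=\sum_{i<j}|F_{ij}|^2$, and
we write $\omega_n$ for the volume of $S^n$. The energy
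\begin{equation}
\E(A):=\int_{S^n}|F|^{n/2}
\end{equation}
depends only on the conformal class of the sphere. In 1975,
Belavin--Polyakov--Schwartz--Tyupkin \cite{BPST} found its least value on
nontrivial bundles in dimension four (see also \cite{AHS}):

\begin{thm}\label{bpst}
If $E$ is a nontrivial bundle over $S^4$, then $\E(A)\ge8\pi^2$. The basic
instanton attains this value.
\end{thm}

In higher dimensions, Uhlenbeck's gauge theorem \cite{U} leads to a constant
$\varepsilon(n,N)>0$ such that $\E(A)<\varepsilon(n,N)$ forces $E$ to be trivial;
see \cite{Sil}. That argument does not identify the constant, which raises the
following question.

\begin{prob}\label{prob}
For $n\ge5$, what is the infimum of $\E$ over all connections on all nontrivial
bundles over $S^n$, and which connections attain it?
\end{prob}

As far as we know, the answer was not known for any $n\ge5$. The proof of Theorem
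\ref{bpst} compares the energy with a characteristic form. Tchrakian \cite{T} and
Grossman--Kephart--Stasheff \cite{GKS} extended this comparison to certain
conformally invariant actions in dimensions divisible by four. It gives no
information on bundles whose real characteristic classes vanish, and these
include all bundles over odd-dimensional spheres.

A second approach is the Bochner method. Its nonlinear term is $\ip{F^\#}{F}$,
where
\begin{equation}\label{sharp}
F^\#_{ij}:=\sum_k[F_{ik},F_{kj}].
\end{equation}
The isolation theorems of Bourguignon--Lawson \cite{BL} rest on the following
estimate, which is optimal for $n=3,4$.

\begin{thm}\label{bl}
Every $F\in\Lambda^2\R^n\otimes\so(N)$ satisfies
$\ip{F^\#}{F}\le\frac{2(n-2)}{\sqrt{n(n-1)}}|F|^3$.
\end{thm}

Later work includes $L^{n/2}$ gap theorems for Yang--Mills fields
\cite{Ger,Fe}, a sharp conformally invariant gap in dimension four \cite{GKSt},
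and gap theorems for critical points of $\int|F|^p$ \cite{CZ}. These results
concern solutions of an equation, and they do not give the constant in Problem
\ref{prob}.

For minimal submanifolds, Z.~Q.~Lu \cite{Lu} improved the Simons estimate by
passing to the Gram matrix of the shape operators, called the \emph{fundamental
matrix}. He evaluated the equation on a top eigenvector of this matrix and
bounded the resulting Lie brackets by a sharp matrix inequality. Wu--Yang
\cite{WY} used this idea to obtain a pinching theorem for minimal Legendrian
submanifolds that is optimal in every dimension. We carry the idea over to
connections, and solve Problem \ref{prob} for all $n\ge15$:

\begin{mainthm}\label{m1}
Let $n\ge15$, and let $A$ be a smooth metric connection on a Riemannian vector
bundle $E$ over $S^n$. Assume that $E$ is nontrivial, or that $A$ is a non-flat
critical point of $\E$. Then
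\begin{equation}\label{main}
\int_{S^n}|F|^{n/2}\ge\Big(\frac{n(n-1)}2\Big)^{n/4}\omega_n .
\end{equation}
Equality holds if and only if, after pulling back by a conformal diffeomorphism,
$(E,A)$ is isomorphic to the sum of $TS^n$ with its Levi-Civita connection and a
trivial flat bundle. If $E$ is nontrivial, the flat summand has rank zero.
\end{mainthm}

The bundle $TS^n$ is nontrivial for $n\ne1,3,7$ \cite{BM}, so \eqref{main} is
optimal for each $n\ge15$. In particular, the Levi-Civita connection is an
absolute minimizer of $\E$ on $TS^n$, for odd $n$ as well as for even $n$.

The algebraic part of the proof lowers the constant of Theorem \ref{bl} by a
factor of $\sqrt2$, to its best value:

\begin{mainthm}\label{m2}
Let $n\ge15$. For every $N$ and every $F\in\Lambda^2\R^n\otimes\so(N)$,
\begin{equation}\label{cubic}
\ip{F^\#}{F}\le(n-2)\sqrt{\frac2{n(n-1)}}\;|F|^3 .
\end{equation}
Equality holds for the curvature tensor of the round sphere.
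\end{mainthm}

We do not settle the dimensions $5\le n\le14$. There we prove \eqref{main} with
$\frac{n(n-1)}2$ replaced by the smaller number $\frac{105}{169}(n-2)^2$. Some
restriction on $n$ is necessary in Main Theorem \ref{m2}, because \eqref{cubic}
is false for $4\le n\le8$ (Remark \ref{low}).

The paper is arranged as follows.

Section \ref{s2} introduces the fundamental matrix of a connection and the
Bochner formula. It also proves a skew-symmetric version of Lu's inequality and a
spherical form of an inequality of Del Pino--Dolbeault \cite{DD}.

Section \ref{s3} proves Main Theorem \ref{m2}. We evaluate the Lagrange equation
of a maximizer on the top eigenvector of its fundamental matrix. This reduces the
case $n=15$ to a commutator inequality for fourteen matrices, which is proved by
a second use of the same idea. An averaging argument covers all larger $n$.

Section \ref{s4} proves Main Theorem \ref{m1}. In the manner of Sacks--Uhlenbeck
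\cite{SU}, we minimize $\int|F|^p$ for $p$ slightly larger than $n/2$. The
minimizers satisfy a Simons type integral inequality that becomes sharp as
$p\to n/2$.

\section{Preliminaries}\label{s2}

\subsection{Connections and their fundamental matrices}

For vectors $a,b$ we put $a\wedge b:=ab^T-ba^T$. Then
$\ip{\xi}{a\wedge b}=a^T\xi b$ for $\xi\in\so(N)$. Our sign convention is
$F(X,Y)=[\n_X,\n_Y]-\n_{[X,Y]}$. The Levi-Civita connection of $S^n$ then has
\[
F_{ij}=e_i\wedge e_j,\qquad F^\#=(n-2)F,\qquad |F|^2=\tfrac12n(n-1).
\]
Hence it gives equality in \eqref{main} and \eqref{cubic}.

For $F\in\Lambda^2\R^n\otimes\so(N)$, the \emph{fundamental matrix} of $F$ is
\begin{equation}
S_{ij}:=\sum_k\ip{F_{ik}}{F_{jk}} .
\end{equation}
It is nonnegative, with trace $2|F|^2$. The numbers
$\tau_{ijk}:=\ip{[F_{ij},F_{jk}]}{F_{ik}}$ are symmetric in $i,j,k$, and
\begin{equation}\label{tri}
\ip{F^\#}{F}=3\sum_{i<j<k}\tau_{ijk}.
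\end{equation}
This cubic form is $O(n)$-invariant, and its gradient is $3F^\#$.

\subsection{The Simons type identity}

For an $\so(E)$-valued two-form $\alpha$, put
$(F\#\alpha)_{ij}:=\frac12\sum_k([F_{ik},\alpha_{kj}]+[\alpha_{ik},F_{kj}])$.
The Bochner formula on $S^n$ \cite[Theorem 3.10]{BL} reads
\begin{equation}\label{boch}
(d_Ad_A^*+d_A^*d_A)\alpha=\n^*\n\alpha+2(n-2)\alpha-2F\#\alpha .
\end{equation}
Integration by parts gives
\begin{equation}\label{weak}
\int\ip{d_A\alpha}{d_A\beta}+\ip{d_A^*\alpha}{d_A^*\beta}
=\int\ip{\n\alpha}{\n\beta}+2(n-2)\ip\alpha\beta-2\ip{F\#\alpha}{\beta}.
\end{equation}
By the Sobolev embedding, both sides are continuous in $A\in W^{1,n/2}$ and in
$\alpha,\beta\in W^{1,2}$. So \eqref{weak} holds for all such $A,\alpha,\beta$.

\subsection{On Lu's inequality}

The next lemma is the skew-symmetric counterpart of \cite[Lemma 2]{Lu}. Its proof
follows Lu's reduction to a graph.

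\begin{lem}\label{lu}
Let $\omega\in\so(N)$ with $|\omega|=1$. Let $\xi_2,\dots,\xi_k\in\so(N)$ be
mutually orthogonal, with $|\xi_j|^2\le y$. Then
\[
\sum_{j=2}^k|[\omega,\xi_j]|^2\le\sum_{j=2}^k|\xi_j|^2+2y .
\]
\end{lem}

\begin{proof}
In a suitable basis $\omega=\sum_a\theta_a\,e_{2a-1}\wedge e_{2a}$, with
$\theta_a\ge0$ and $\sum\theta_a^2=1$. The operator
$T:=-(\operatorname{ad}\omega)^2$ has the eigenvalues $(\theta_a\pm\theta_b)^2$
for $a<b$, each twice. Its other eigenvalues are $0$ or $\theta_a^2$.

Join $a$ to $b$ when $\theta_a+\theta_b>1$. Let $l$ be the number of edges of
this graph, and let $M$ be its edge--vertex incidence matrix. The nonnegative
matrix $MM^T$ has row sums at most $l+1$, so
\[
\sum_{\text{edges}}(\theta_a+\theta_b)^2=|M\theta|^2\le l+1 .
\]
Thus $\tr(T-I)_+\le2$. Since $T\le I+(T-I)_+$ and the $\xi_j$ are orthogonal, we
get $\sum\ip{T\xi_j}{\xi_j}\le\sum|\xi_j|^2+y\tr(T-I)_+$.
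\end{proof}

\subsection{A Gagliardo--Nirenberg inequality on the sphere}

Let $1<q\le\frac n{n-2}$ and $\vartheta=\frac{n(q-1)}{q(n+2-(n-2)q)}$. Del
Pino--Dolbeault \cite{DD} proved that the best constant in
\[
\|f\|_{2q}\le C\|\n f\|_2^{\vartheta}\|f\|_{q+1}^{1-\vartheta}
\qquad(f\in L^{q+1}(\R^n),\ \n f\in L^2(\R^n))
\]
is attained exactly by the multiples of $(s+|x-x_0|^2)^{-1/(q-1)}$ with $s>0$.

\begin{lem}\label{gn}
Let $u\ge0$ and $u\not\equiv0$, with $u^{(n-1)/2}\in W^{1,2}(S^n)$. Then
\begin{equation}\label{gns}
\int u^{n+1}\le\Big(\frac1{\omega_n}\int u^n\Big)^{2/n}
\int\big(u^{n-3}|\n u|^2+u^{n-1}\big).
\end{equation}
If equality holds, then $u^2g$ is a constant multiple of the pull-back of the
round metric $g$ by a conformal diffeomorphism.
\end{lem}

\begin{proof}
Take $q=\frac{n+1}{n-1}$ and $f=U^{(n-1)/2}$. Then $\vartheta=1/q$, and the
inequality of \cite{DD} becomes
\begin{equation}\label{gne}
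\int_{\R^n}U^{n+1}\le\Big(\frac1{\omega_n}\int_{\R^n}U^n\Big)^{2/n}
\int_{\R^n}U^{n-3}|\n U|^2 .
\end{equation}
The constant is read off from the extremal $\sigma=2/(1+|x|^2)$, for which all
three integrals equal $\omega_n$.

Let $t$ be a height function on $S^n$. In the two stereographic charts we have
$g=\sigma^2dx^2$ with $\sigma=1\mp t$. Put $U=u\sigma$. Since
$|\n t|^2=1-t^2$, we obtain
\begin{gather*}
\int_{\R^n}U^n=\int_{S^n}u^n,\qquad
\int_{\R^n}U^{n+1}=\int_{S^n}(1\mp t)u^{n+1},\\
\int_{\R^n}U^{n-3}|\n U|^2=\int_{S^n}(1\mp t)u^{n-3}|\n u|^2
\mp2u^{n-2}\ip{\n u}{\n t}+(1\pm t)u^{n-1}.
\end{gather*}
Adding the two instances of \eqref{gne} gives \eqref{gns}. Equality forces
$u\sigma=c/(s+|x-x_0|^2)$, which is the stated form of $u$.
\end{proof}

\section{An optimal estimate for the cubic term}\label{s3}

\subsection{A commutator inequality for fourteen matrices}

Ge \cite{Ge} proved that
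$\sum_{i,j}|[\xi_i,\xi_j]|^2\le\frac43(\sum_j|\xi_j|^2)^2$ for any family of
skew-symmetric matrices. We need a bound that also involves the Gram matrix, and
that is an equality for $\xi_j=e_0\wedge e_j$, $1\le j\le14$.

\begin{pro}\label{star}
For all $\xi_1,\dots,\xi_{14}\in\so(N)$,
\begin{equation}
\sum_{i,j}|[\xi_i,\xi_j]|^2\le\frac{167}{210}\Big(\sum_j|\xi_j|^2\Big)^2
+\frac{28}{15}\sum_{i,j}\ip{\xi_i}{\xi_j}^2 .
\end{equation}
\end{pro}

\begin{proof}
Let $\mu$ be the maximum of
$\sum|[\xi_i,\xi_j]|^2-\frac{28}{15}\sum\ip{\xi_i}{\xi_j}^2$ subject to
$\sum|\xi_j|^2=1$, and suppose that $\mu>\frac{167}{210}$. Orthogonal
recombinations of the $\xi_j$ do not change the problem. So we may take a
maximizer whose members are mutually orthogonal, with $y_j:=|\xi_j|^2$ and
$y:=y_1=\max_jy_j$. The Lagrange equations are
\begin{equation}\label{lag}
-\sum_i[\xi_i,[\xi_i,\xi_j]]=\big(\mu+\tfrac{28}{15}y_j\big)\xi_j .
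\end{equation}
Pair the first equation with $\xi_1$. Lemma \ref{lu} gives
$\mu+\frac{28}{15}y\le(1-y)+2y$, and therefore
\begin{equation}\label{y}
y<\tfrac{43}{182}.
\end{equation}

Next, let $\alpha>0$ be the largest eigenvalue of the fundamental matrix
$\sum_j\xi_j\xi_j^T$ on $\R^N$, with unit eigenvector $e$. Write
\[
\xi_j=e\wedge a_j+\eta_j,\qquad a_j\perp e,\quad\eta_j\in\so(e^\perp),
\]
and put
\[
P:=\sum_ja_ja_j^T,\qquad H:=\sum_j\eta_j\eta_j^T,\qquad
U:=\sum_{i,j}\ip{a_i}{a_j}\ip{\eta_i}{\eta_j},\qquad\varepsilon:=1-\alpha .
\]
By the choice of $e$,
\begin{equation}\label{top}
\tr P=\alpha,\qquad\tr H=2\varepsilon,\qquad\sum_j\eta_ja_j=0,\qquad
P+H\le\alpha I .
\end{equation}
The brackets are
\begin{align*}
[\xi_i,e\wedge a_j]&=-a_i\wedge a_j+e\wedge\eta_ia_j,\\
[\xi_i,\xi_j]&=-a_i\wedge a_j+[\eta_i,\eta_j]+e\wedge(\eta_ia_j-\eta_ja_i).
\end{align*}
Let $B:=\sum_{i,j}\ip{\eta_ia_j}{\eta_ja_i}$. The third relation in \eqref{top}
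gives $\sum_{i,j}\ip{[\eta_i,\eta_j]}{a_i\wedge a_j}=B$. The two Gram matrices
$G_1=(\ip{a_i}{a_j})$ and $G_2=(\ip{\eta_i}{\eta_j})$ add up to
$\operatorname{diag}(y_j)$, so $\sum_jy_j|a_j|^2=\tr P^2+U$. Pairing \eqref{lag}
with $e\wedge a_j$ and summing over $j$ now yields
\begin{equation}\label{vertex}
\mu\alpha+\tfrac{28}{15}(\tr P^2+U)=\alpha^2-\tr P^2+\tr(PH)-2B .
\end{equation}
We estimate $B$, $U$ and $\tr(PH)$ in turn.

Put $w_{r,pq}:=\sum_j(a_j)_r(\eta_j)_{pq}$. Then $\sum w_{r,pq}^2=2U$ and
$B=\sum w_{r,pq}w_{q,pr}$. Hence
\begin{equation}\label{B}
|B|\le2U .
\end{equation}

From $G_1+G_2\le yI$ we get $\tr G_1^2\le y\alpha-U$ and
$\tr G_2^2\le y\varepsilon-U$. Since $U=\tr(G_1G_2)$, it follows that
$U^2\le(y\alpha-U)(y\varepsilon-U)$. As $\alpha+\varepsilon=1$, this says
\begin{equation}\label{U}
U\le y\alpha\varepsilon .
\end{equation}

The matrix $P$ has rank at most $14$. Let $p_1,\dots,p_{14}$ be its nonzero
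eigenvalues, completed by zeros, and put
\[
s:=\sum_i\big(p_i-\tfrac\alpha{14}\big)^2=\tr P^2-\tfrac{\alpha^2}{14}.
\]
In an eigenbasis of $P$, the diagonal entries $h_i$ of $H$ satisfy
$0\le h_i\le\alpha-p_i$ and $\sum h_i\le2\varepsilon$, by \eqref{top}. Moreover,
\[
\tfrac{36}{13}\big(t-\tfrac\alpha{14}\big)^2-\big(t-\tfrac\alpha7\big)(\alpha-t)
=\tfrac1{13}\big(7t-\tfrac{10}7\alpha\big)^2\ge0\qquad(t\in\R).
\]
Consequently
\begin{equation}\label{PH}
\tr(PH)\le\tfrac\alpha7\sum_ih_i+\sum_i\big(p_i-\tfrac\alpha7\big)_+(\alpha-p_i)
\le\tfrac27\alpha\varepsilon+\tfrac{36}{13}s .
\end{equation}

Inserting \eqref{y} and \eqref{B}--\eqref{PH} into \eqref{vertex}, we find
\[
\mu\alpha+\tfrac{43}{210}\alpha^2+\tfrac{43}{15}s\le\alpha^2
+\big(\tfrac27+\tfrac{32}{15}\cdot\tfrac{43}{182}\big)\alpha\varepsilon
+\tfrac{36}{13}s .
\]
But $\mu\alpha>\frac{167}{210}(\alpha^2+\alpha\varepsilon)$, so
\[
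\tfrac1{182}\,\alpha\varepsilon+\big(\tfrac{43}{15}-\tfrac{36}{13}\big)s<0 .
\]
Both terms are nonnegative, and this is a contradiction.
\end{proof}

\subsection{The largest eigenvalue of the fundamental matrix}

Let $n=15$, and let $F$ maximize $\ip{F^\#}{F}/|F|^3$. We may assume that the
maximum is positive. After scaling $F$, the Lagrange equation is $F^\#=F$, and
the maximum equals $1/|F|$. We have to show that $|F|^2\ge\frac{105}{169}$.

Let $m>0$ be the largest eigenvalue of $(S_{ij})$, with unit eigenvector $e_0$.
Choose an orthonormal basis $e_1,\dots,e_{14}$ of $e_0^\perp$ such that the
matrices $\xi_j:=F_{0j}$ are mutually orthogonal. With $j,k$ running from $1$ to
$14$, put
\[
y_j:=\frac{|\xi_j|^2}m,\qquad x:=\sum_jy_j^2,\qquad
C_j:=\sum_k|[\xi_j,\xi_k]|^2,\qquad c:=\frac1{m^2}\sum_jC_j .
\]
Note that $\sum y_j=1$. Pairing $F_{0j}=F^\#_{0j}$ with $\xi_j$ gives
\begin{equation}\label{edge}
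my_j=\sum_k\ip{F_{kj}}{[\xi_j,\xi_k]} .
\end{equation}
Sum over $j$ and use $\sum_{j,k}|F_{jk}|^2=2(|F|^2-m)$. The Cauchy--Schwarz
inequality yields
\begin{equation}\label{c1}
2c\,(|F|^2-m)\ge1 .
\end{equation}
Since $m$ is the largest eigenvalue, we also have
$\sum_k|F_{jk}|^2=S_{jj}-my_j\le m(1-y_j)$. So \eqref{edge} implies
$my_j^2\le(1-y_j)C_j$, and in particular $y_j<1$. By Jensen's inequality with
the weights $y_j$,
\begin{equation}\label{c2}
cm\ge\sum_j\frac{y_j^2}{1-y_j}\ge\frac x{1-x}.
\end{equation}
Together, \eqref{c1} and \eqref{c2} give $2c|F|^2\ge\frac{1+x}{1-x}$.

The convex function $\frac{1+x}{1-x}$ lies above its tangent line at
$x=\frac1{14}$. Hence Proposition \ref{star} gives
\[
c\le\frac{167}{210}+\frac{28}{15}x
=\frac{169}{210}\Big(\frac{15}{13}+\frac{392}{169}\Big(x-\frac1{14}\Big)\Big)
\le\frac{169}{210}\cdot\frac{1+x}{1-x}.
\]
Therefore $|F|^2\ge\frac{105}{169}$, which is \eqref{cubic} for $n=15$.

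Now let $n>15$, and assume \eqref{cubic} in dimension $n-1$. For a given $F$,
choose an orthonormal basis in which all diagonal entries of $(S_{ij})$ are
equal. Such a basis exists for every symmetric matrix. The restriction of $F$ to
$e_i^\perp$ then has squared norm $\frac{n-2}n|F|^2$ for each $i$. Every term of
\eqref{tri} occurs in exactly $n-3$ of these restrictions, so
\[
(n-3)\ip{F^\#}{F}\le n(n-3)\sqrt{\frac2{(n-1)(n-2)}}
\Big(\frac{n-2}n\Big)^{3/2}|F|^3 .
\]
This is \eqref{cubic} in dimension $n$, and Main Theorem \ref{m2} is proved. For
$n<15$ we can extend $F$ by zero to $\R^{15}$. Thus we have obtained:

\begin{thm}\label{alg}
Put $\Lambda_n:=\sqrt{n(n-1)/2}$ for $n\ge15$, and
$\Lambda_n:=\frac{\sqrt{105}}{13}(n-2)$ for $5\le n\le14$. Then every
$F\in\Lambda^2\R^n\otimes\so(N)$ satisfies
\[
\ip{F^\#}{F}\le\frac{n-2}{\Lambda_n}|F|^3 .
\]
\end{thm}

\begin{rem}\label{low}
The orthogonal projection of $\so(4)$ onto its self-dual part has $F^\#=2F$ and
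$|F|^2=3$. The resulting ratio $2/\sqrt3$ exceeds the constant in \eqref{cubic}
for $4\le n\le8$.
\end{rem}

\section{Connections of least conformal energy}\label{s4}

In this section $n\ge5$ and $p\ge n/2$. We write
\[
\E_p(A):=\int|F|^p,\qquad\varphi:=|F|,\qquad V:=\varphi^{(p-2)/2}F .
\]
Suppose that $A\in W^{1,p}$ and $V\in W^{1,2}$. Then the chain rule applied to
$F=|V|^{2/p-1}V$ defines $\n F$ almost everywhere on $\{F\ne0\}$, and
$\varphi^{p-2}|\n F|^2$ is integrable there. We call such an $A$ \emph{regular}
if this derivative satisfies the Bianchi identity. Smooth connections are
regular.

\subsection{A Simons type integral inequality}

Let $A$ be a regular critical point of $\E_p$. Put
\[
a:=\frac{n-5}2,\qquad b:=p-2,\qquad
\kappa:=\frac{2(p-\frac n2)(p-\frac52)}{n-2},
\]
and assume that $\kappa<1$. On $\{F\ne0\}$ let $v:=\n\log\varphi$ and
$W_j:=\sum_iv_iF_{ij}$. Then $|W|\le|\n\varphi|\le|\n F|$. The form
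$\varphi^bF=|V|^{1-2/p}V$ lies in $W^{1,1}$, so the equation
$d_A^*(\varphi^bF)=0$ gives
\begin{equation}\label{el}
\sum_i\n_iF_{ij}=-bW_j\qquad\text{a.e.\ on }\{F\ne0\}.
\end{equation}

We first derive a Kato type inequality. Consider the tensors
\[
T_{k,ij}:=\tfrac23v_kF_{ij}+\tfrac13(v_iF_{kj}+v_jF_{ik}),\qquad
Z_{k,ij}:=\delta_{ki}W_j-\delta_{kj}W_i ,
\]
with the norm given by summing over $k$ and over $i<j$. The tensor $T$ is
$v\otimes F$ minus its totally skew part, while $\n F$ and $Z$ have no totally
skew part. Using \eqref{el}, we get
\begin{gather*}
\ip{\n F}{T}=|\n\varphi|^2,\qquad\ip{\n F}{Z}=-b|W|^2,\\
|T|^2=\tfrac23|\n\varphi|^2+\tfrac13|W|^2,\qquad\ip TZ=|W|^2,\qquad
|Z|^2=(n-1)|W|^2 .
\end{gather*}
Expanding $|\n F-\frac32T+\frac12Z|^2\ge0$ gives
\begin{equation}\label{kato}
|\n F|^2\ge\tfrac32|\n\varphi|^2+\big(b-\tfrac{n-4}4\big)|W|^2 .
\end{equation}

Next we test the Bochner formula with the weight $\varphi^a$. This exponent is
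suggested by Obata's argument \cite{O}, applied to the conformal metric
$\varphi g$. Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on
$[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $0<2\delta<1<K$, put
\[
\chi(t):=\zeta(t/\delta)\min(t,K)^a .
\]
The forms $\alpha=\zeta(2\varphi/\delta)F$ and $\beta=\chi(\varphi)F$ are
Lipschitz functions of $V$, so they lie in $W^{1,2}$. On $\{\varphi>\delta\}$ we
have $\alpha=F$ and $d_A\alpha=0$. Outside this set, $\beta$ and $\n\beta$ vanish
almost everywhere. By \eqref{weak} and \eqref{el},
\begin{equation}\label{id}
\int\chi\big(|\n F|^2-b^2|W|^2+2(n-2)\varphi^2-2\ip{F^\#}{F}\big)
+\varphi\chi'\big(|\n\varphi|^2+b|W|^2\big)=0 .
\end{equation}

On $\{\varphi<K\}$ we have $\varphi\chi'\ge a\chi$. By \eqref{kato}, the gradient
terms in \eqref{id} are there at least $\chi$ times
\begin{align*}
\big(a+\tfrac32\big)|\n\varphi|^2+\big(b-\tfrac{n-4}4+ab-b^2\big)|W|^2
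&=\tfrac{n-2}2|\n\varphi|^2-\big(p-\tfrac n2\big)\big(p-\tfrac52\big)|W|^2\\
&\ge\tfrac{n-2}2(1-\kappa)|\n\varphi|^2 .
\end{align*}
On $\{\varphi>K\}$ they are at least $-b^2\varphi^{p-2}|\n F|^2$, because
$a\le p-2$. The integral of this error over $\{\varphi>K\}$ tends to zero as
$K\to\infty$. Finally, $V\in W^{1,2}$ gives $\varphi\in L^{pn/(n-2)}$, so
$\varphi^{a+3}=\varphi^{(n+1)/2}$ is integrable.

Letting $K\to\infty$ and $\delta\to0$, and using Theorem \ref{alg}, we arrive at
\[
\int\varphi^a\Big(\frac{1-\kappa}4|\n\varphi|^2+\varphi^2
-\frac{\varphi^3}{\Lambda_n}\Big)\le0 .
\]
In particular $\varphi^{(n-1)/4}\in W^{1,2}$. We substitute
$\varphi=\Lambda_nu^2$ and compare with Lemma \ref{gn}. This proves:

\begin{pro}\label{simons}
Let $A$ be a regular critical point of $\E_p$ with $\kappa<1$, and let
$u=(|F|/\Lambda_n)^{1/2}$. Then
\begin{equation}\label{sim}
\int(1-\kappa)u^{n-3}|\n u|^2+u^{n-1}-u^{n+1}\le0 .
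\end{equation}
If $F\not\equiv0$, then
\begin{equation}\label{gap}
\Big(\frac1{\omega_n}\int|F|^{n/2}\Big)^{2/n}\ge(1-\kappa)\Lambda_n .
\end{equation}
\end{pro}

\subsection{Minimizers of the subcritical energies}

We use the following known results. They hold on any closed manifold, for any
compact structure group.
\begin{itemize}
\item (Uhlenbeck \cite{U}.) Let $p>n/2$. A sequence of connections with bounded
$\E_p$ has a subsequence that converges weakly in $W^{1,p}$ after $W^{2,p}$ gauge
transformations. Also, on small balls a $W^{1,p}$ connection has a $W^{2,p}$
gauge in which $\|A\|_{W^{1,p}}\le C\|F\|_{L^p}$.
\item (See \cite{DK,We}.) The Yang--Mills flow $\partial_tA=-d_A^*F$ with smooth
initial value has a smooth solution for a short time. The solution continues as
long as $\sup|F|$ stays bounded.
\end{itemize}

\begin{lem}\label{min}
Let $p>n/2$, and let $I$ be the infimum of $\E_p$ over the smooth metric
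connections on $E$. Then $I$ is attained by a regular critical point of $\E_p$.
\end{lem}

\begin{proof}
We first improve a minimizing sequence by running the flow for a short time. By
\eqref{boch}, the curvature evolves by $\partial_tF=-\n^*\n F-2(n-2)F+2F^\#$.
Put $D:=\int\varphi^{p-2}|\n F|^2$. Then
\[
\frac d{dt}\E_p\le-pD+C\int\varphi^{p+1}
\le-pD+C\|\varphi\|_p\,\|\varphi^{p/2}\|_{2p/(p-1)}^2 .
\]
Since $\frac{2p}{p-1}<\frac{2n}{n-2}$, the Sobolev and interpolation inequalities
give a constant $C_1=C_1(n,p,I)$ such that
\begin{equation}\label{flow}
\frac d{dt}\E_p\le-D+C_1\qquad\text{as long as }\E_p\le I+1 .
\end{equation}
Moreover $(\partial_t-\Delta)\varphi\le C\varphi^2$ in the weak sense. So, for
$t\le1$,
\[
\|\varphi(t)\|_\infty\le\|\varphi(0)\|_\infty
+C\int_0^t(t-s)^{-n/(2p)}\|\varphi(s)\|_p\|\varphi(s)\|_\infty\,ds .
\]
As $n/(2p)<1$, Gronwall's lemma for weakly singular kernels shows that the flow
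does not blow up on $[0,1]$ while $\E_p\le I+1$.

Take small numbers $t_j\downarrow0$ and smooth connections with
$\E_p\le I+t_j$. By \eqref{flow}, their flows exist on $[0,t_j]$ and satisfy
$\E_p\le I+(1+C_1)t_j$. Since $\E_p\ge I$, we also get
$\int_0^{t_j}D\,dt\le(1+C_1)t_j$. Choosing a suitable time in each interval, we
obtain a smooth minimizing sequence $A_j$ with $D(A_j)\le1+C_1$.

After changing gauge and passing to a subsequence, $A_j\to A$ weakly in $W^{1,p}$
and strongly in $L^n$. The norms $\|\n^{A_j}V_j\|_2$ are bounded. By Kato's
inequality, $V_j$ is bounded in $L^{2n/(n-2)}$, and hence in $W^{1,2}$. So a
further subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$. It
follows that $F_j\to F_A$ in $L^p$, that $V\in W^{1,2}$, and that $\E_p(A)=I$.

Smooth connections are dense in $W^{1,p}$. Thus $A$ minimizes $\E_p$ in that
space, and it is a critical point. The Bianchi identity for $A_j$ can be written
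as
\[
|V_j|\,d_{A_j}V_j=\tfrac{p-2}p\,d|V_j|\wedge V_j .
\]
Each side is the product of a strongly and a weakly convergent sequence in $L^2$.
So the identity holds in the limit, and $A$ is regular.
\end{proof}

\subsection{A characterization of the Levi-Civita connection}

Assume that $E$ is nontrivial. Take $p>n/2$ so close to $n/2$ that $\kappa<1$.
Suppose that the minimizer of Lemma \ref{min} were flat. Then it would vanish in
Uhlenbeck's local gauges, and the transition functions would be locally constant.
Since $S^n$ is simply connected, $E$ would be trivial. So the minimizer is not
flat, and \eqref{gap} applies to it. By H\"older's inequality, every smooth
connection on $E$ then satisfies
\[
\Big(\frac1{\omega_n}\int|F|^p\Big)^{1/p}\ge(1-\kappa)\Lambda_n .
\]
As $p\downarrow n/2$ we have $\kappa\to0$, and we obtain
$\E(A)\ge\Lambda_n^{n/2}\omega_n$. For a smooth non-flat critical point of $\E$ on
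any bundle, the same bound is \eqref{gap} with $p=n/2$.

Now let $n\ge15$, and suppose that equality holds. If $E$ is nontrivial, then $A$
minimizes $\E$. So in either case $A$ is a smooth critical point. Since
$\int u^n=\omega_n$, the inequality \eqref{sim} with $\kappa=0$ forces equality
in Lemma \ref{gn}. After pulling back by a conformal diffeomorphism, we may
therefore assume that $|F|\equiv\Lambda_n$. Then $d_A^*F=0$, and \eqref{boch}
gives
\[
\int|\n F|^2=2\int\big(\ip{F^\#}{F}-(n-2)|F|^2\big)\le0 .
\]
Thus $F$ is parallel.

By the Ricci identity, $F:\so(T_xS^n)\to\so(E_x)$ is then a homomorphism of Lie
algebras. All the elements $e_i\wedge e_j$ are conjugate, so
$|F|^2=\frac12n(n-1)$ means that $|F_{12}|=1$. Write the nonzero eigenvalues of
$F_{12}$ as $\pm\sqrt{-1}\,\theta_a$. Then $\theta_a\in\frac12\mathbb Z$ and
$\sum\theta_a^2=1$. Consider a nontrivial irreducible summand of
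$E_x\otimes\mathbb C$. The first entry of its highest weight is $\frac12$ or $1$.
\begin{itemize}
\item If it is $\frac12$, the summand is a spin or half-spin module. Its
dimension exceeds $8$, so $\sum\theta_a^2>1$, which is impossible.
\item If it is $1$, the summand is $\Lambda^k\mathbb C^n$ with $1\le k<n/2$, or
one half of $\Lambda^{n/2}\mathbb C^n$. The eigenvalue $\sqrt{-1}$ is simple on
it only when it is $\mathbb C^n$.
\end{itemize}
Hence $E_x$ is the sum of $\R^n$ and a trivial module.

The maps $T_xS^n\to E_x$ that intertwine the two curvature tensors form a
parallel, flat subbundle of $\operatorname{Hom}(TS^n,E)$. Since $S^n$ is simply
connected, there is a parallel isometric embedding $TS^n\to E$. Its orthogonal
complement is flat, and so it is trivial. As $TS^n\oplus\R$ is trivial, this
complement has rank zero when $E$ is nontrivial.

Conversely, these connections have parallel curvature of norm $\Lambda_n$. They
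and their conformal images are therefore critical points of $\E$ with energy
$\Lambda_n^{n/2}\omega_n$. We have proved the following theorem, which contains
Main Theorem \ref{m1}.

\begin{thm}
Let $n\ge5$, and let $A$ be a smooth metric connection on a Riemannian vector
bundle $E$ over $S^n$. If $E$ is nontrivial, or if $A$ is a non-flat critical
point of $\E$, then
\[
\E(A)\ge\Lambda_n^{n/2}\omega_n .
\]
For $n\ge15$, equality holds exactly for the conformal images of the Levi-Civita
connection of $TS^n$ and, on trivial bundles, for their sums with trivial flat
connections.
\end{thm}

\end{document}
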